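\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\abs}[1]{|#1|}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\BNorm}[2]{\Big\|#1\Big\|_{#2}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathscr{M}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[The multiplier theorem in UMD spaces]{A direct proof of the Mihlin--H\"ormander multiplier theorem in every UMD space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B15 (Primary); 46B09, 60G46 (Secondary)}
\keywords{Fourier multiplier, UMD space, martingale transform}

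\begin{abstract}
Let $X$ be a UMD space and $m$ a scalar-valued symbol with $\abs{\partial^\alpha m(\xi)}\lesssim\abs{\xi}^{-\abs{\alpha}}$ for those $\alpha\in\{0,1\}^n$ which satisfy $\abs{\alpha}\leq\floor{n/2}+1$. We deduce the boundedness of $T_m$ on $L^p(\R^n;X)$, $1<p<\infty$, directly from the definition of UMD. This gives a simpler proof of a theorem of Hyt\"onen, in which the order is $\floor{n/\max(t,q')}+1$ for a space of type $t$ and cotype $q$, and shows that type and cotype can be left out of it. The same holds for the fractional version of that theorem.
\end{abstract}

\maketitle

\section{Introduction}

A bounded measurable function $m$ on $\R^n\setminus\{0\}$ defines the multiplier operator
\begin{equation*}
  T_mf(x)=\int_{\R^n}m(\xi)\hat f(\xi)e^{ix\cdot\xi}\ud\xi,\qquad
  \hat f(\xi)=\frac{1}{(2\pi)^n}\int_{\R^n}f(x)e^{-ix\cdot\xi}\ud x.
\end{equation*}
It is bounded on $L^p(\R^n)$, $1<p<\infty$, as soon as enough derivatives of $m$ obey $\abs{\partial^\alpha m(\xi)}\lesssim\abs{\xi}^{-\abs{\alpha}}$. Mihlin \cite{Mihlin} used the multi-indices $\alpha\in\{0,1\}^n$, H\"ormander \cite{Hormander} those with $\abs{\alpha}\leq\floor{n/2}+1$, and Hyt\"onen \cite{Hyt04} only those which belong to both families.

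For functions with values in a UMD space $X$, theorems of Mihlin's kind are due to Bourgain \cite{Bourgain}, McConnell \cite{McC84} and Zimmermann \cite{Zimmermann}. In the later theorems of H\"ormander's kind, the number of derivatives depends on the geometry of $X$. Girardi and Weis \cite{GW} need $\floor{n/r}+1$ of them when $X$ has Fourier-type $r$. For scalar-valued symbols, Hyt\"onen \cite{Hyt10} lowered this to $\floor{n/\max(t,q')}+1$, where $X$ has type $t$ and cotype $q$, and he raised the question whether $\floor{n/2}+1$ is always enough.

The proof in \cite{Hyt10} combines several substantial results. It uses Bourgain's Littlewood--Paley inequality, Bourgain's estimate for translations, and a contraction principle under cotype from \cite{HV}, which rests on Pisier's factorization of $(q,1)$-summing operators. A kernel estimate from \cite{Hyt04} and vector-valued Calder\'on--Zygmund theory then give the full range of $p$, and duality gives the assertion involving type.

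This note gives a proof which needs none of these. Besides the definition of UMD, it uses basic Fourier analysis of scalar functions: the inversion formula, Plancherel's theorem and the Fourier transform of the Poisson kernel. All exponents $p$ are treated at once. As type and cotype do not enter, the proof yields the order $\floor{n/2}+1$ in every UMD space. This contains the theorem of \cite{Hyt10}, since $\max(t,q')\leq2$, and answers the question above; we do not know of an earlier answer.

The main observation is as follows. Each dyadic piece of $T_m$ is an average of translations, and we may draw a \emph{separate} random translation at each scale. Then only the $L^1$ norms of the kernels matter, and we are left with operators having one translation per scale. These are obtained from two martingale transforms of a random walk with Poisson kernel steps.

The devices in the second half of this argument have well-known ancestors. Splitting the scales into logarithmically many classes goes back to the translation estimates of Bourgain \cite{Bourgain} and Figiel \cite{Figiel}; see \cite{Hyt11} for a simplified account. That a swap of two sets of equal measure is a martingale transform underlies both \cite{Figiel} and McConnell's decoupling inequality \cite{McC89}. Martingales attached to the Poisson kernel were applied to multipliers in \cite{McC84}. Our way of reading off the symbol is a discrete form of the method of Ba\~nuelos and Bogdan \cite{BB}, which was extended to certain non-symmetric symbols in \cite{BW} and to UMD spaces in \cite{Yar}. Finally, averaging separately in each term is the device by which $R$-bounds pass to convex hulls \cite{CPSW}.

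\subsection*{Notation}
Throughout, $X$ is a complex UMD space and $p\in(1,\infty)$. The UMD property (see \cite[Chapter~4]{HNVW}) means that for each such $p$ there is a finite $\beta=\beta_{p,X}$ with
\begin{equation}\label{eq:UMD}
  \BNorm{\sum_k a_kd_k}{L^p(\Omega;X)}\leq\beta\BNorm{\sum_kd_k}{L^p(\Omega;X)}
\end{equation}
for all finite martingale difference sequences $(d_k)$ and all scalars $\abs{a_k}\leq1$. We write $\Norm{m}{\M}$ for the best constant in $\Norm{T_mf}{L^p(\R^n;X)}\leq C\Norm{f}{L^p(\R^n;X)}$, where $f$ ranges over the dense subspace $\mathscr{S}(\R^n)\otimes X$. Among uniformly bounded symbols, an estimate $\Norm{m}{\M}\leq C$ passes to averages, by Fubini's theorem and Minkowski's inequality. It also passes to almost everywhere limits, by dominated convergence and Fatou's lemma.

\section{The conditions on the symbol}

This section concerns scalar functions only. For $h\in\R^n$ and $\alpha\in\{0,1\}^n$, let
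\begin{equation*}
  \Delta_h^\alpha:=\prod_{l:\alpha_l=1}(I-\tau_{h_le_l}),\qquad
  \tau_hg(\xi):=g(\xi-h),\qquad h^\alpha:=\prod_{l:\alpha_l=1}h_l.
\end{equation*}
As in \cite{Hyt04,Hyt10}, the \emph{Mihlin--H\"older condition} of order $\gamma\in(0,1]$ is
\begin{equation}\label{eq:MH}
  \abs{\Delta_h^\alpha m(\xi)}\leq A\abs{h^\alpha}^\gamma\abs{\xi}^{-\abs{\alpha}\gamma}
  \qquad\text{for all }\alpha\in\{0,1\}^n\text{ and }\abs{\xi}>2\abs{h}.
\end{equation}
The case $\alpha=0$ says that $\abs{m}\leq A$. The condition is invariant under dilations of $m$, so the normalization of the Fourier transform is immaterial. The two lemmas below are variants of computations in \cite{Hyt04,Hyt10}, and we prove both.

\begin{lemma}\label{lem:deriv}
Let $d=\floor{n/2}+1$. If $\abs{\partial^\alpha m(\xi)}\lesssim\abs{\xi}^{-\abs{\alpha}}$ for $\alpha\in\{0,1\}^n$ with $\abs{\alpha}\leq d$, then $m$ satisfies \eqref{eq:MH} with $\gamma=d/n\in(\frac12,1]$.
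\end{lemma}

\begin{proof}
Let $\alpha\neq0$ and $r_l:=\abs{h_l}/\abs{\xi}<\frac12$. Among the indices with $\alpha_l=1$, let $\nu\leq\alpha$ select the $\min(\abs{\alpha},d)$ for which $r_l$ is smallest. Write the differences in these directions as integrals of derivatives and expand the other ones. Then $\Delta_h^\alpha m(\xi)$ is a signed sum of $2^{\abs{\alpha-\nu}}$ averages of $h^\nu\partial^\nu m$ over points within distance $\abs{h}<\abs{\xi}/2$ of $\xi$. By the choice of $\nu$, and since $\abs{\nu}/\abs{\alpha}\geq\gamma$,
\begin{equation*}
  \abs{\Delta_h^\alpha m(\xi)}\lesssim r^\nu\leq(r^\alpha)^{\abs{\nu}/\abs{\alpha}}\leq(r^\alpha)^\gamma.\qedhere
\end{equation*}
\end{proof}

With weak derivatives, one gets \eqref{eq:MH} for each $h$ at almost every $\xi$, which is all that will be used.

\begin{lemma}\label{lem:kernel}
Let $m$ satisfy \eqref{eq:MH}, and let $0<\delta<\gamma-\frac12$. If $\eta$ is smooth and supported in $\{\frac12\leq\abs{\xi}\leq2\}$, then $K:=\widehat{\eta m}$ satisfies
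\begin{equation*}
  \int_{\R^n}\abs{K(y)}(1+\abs{y})^\delta\ud y\leq C_{n,\gamma,\delta,\eta}\,A.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\abs{h}\leq\frac18$. The product rule for differences reads
\begin{equation*}
  \Delta_h^\alpha(\eta m)(\xi)=\sum_{\nu\leq\alpha}\Delta_h^\nu m(\xi)\,
  (\Delta_h^{\alpha-\nu}\eta)\Big(\xi-\sum_l\nu_lh_le_l\Big).
\end{equation*}
The last factor is $O(\abs{h^{\alpha-\nu}})$ and vanishes unless $\frac38\leq\abs{\xi}\leq\frac{17}8$, in which case \eqref{eq:MH} applies to the first factor. Thus $\Norm{\Delta_h^\alpha(\eta m)}{2}\lesssim A\abs{h^\alpha}^\gamma$, and by Plancherel's theorem
\begin{equation}\label{eq:Planch}
  \int_{\R^n}\abs{K(y)}^2\prod_{l:\alpha_l=1}\abs{1-e^{ih_ly_l}}^2\ud y\lesssim A^2\abs{h^\alpha}^{2\gamma}.
\end{equation}
Fix $s\in(\delta+\frac12,\gamma)$ and put
\begin{equation*}
  \psi(x):=\int_0^{1/(8n)}\abs{1-e^{irx}}^2\frac{\ud r}{r^{1+2s}},\qquad x\in\R.
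\end{equation*}
A change of variable shows that $\psi(x)\gtrsim\abs{x}^{2s}$ for $\abs{x}\geq1$. Integrate \eqref{eq:Planch} against $h_l^{-1-2s}\ud h_l$ over $(0,1/(8n))$ for each $l$ with $\alpha_l=1$, and sum over $\alpha$. Since $s<\gamma$, the result is
\begin{equation*}
  \int_{\R^n}\abs{K(y)}^2\prod_{l=1}^n(1+\abs{y_l})^{2s}\ud y
  \lesssim\int_{\R^n}\abs{K(y)}^2\prod_{l=1}^n(1+\psi(y_l))\ud y\lesssim A^2.
\end{equation*}
The claim follows by the Cauchy--Schwarz inequality, because $1+\abs{y}\leq\prod_l(1+\abs{y_l})$ and $\prod_l(1+\abs{y_l})^{\delta-s}\in L^2(\R^n)$.
\end{proof}

\section{The main result}

\begin{theorem}\label{thm:main}
Let $X$ be a UMD space and $p\in(1,\infty)$. If $m$ satisfies the Mihlin--H\"older condition \eqref{eq:MH} with some $\gamma>\frac12$, then $T_m$ is bounded on $L^p(\R^n;X)$, and
\begin{equation*}
  \Norm{m}{\M}\leq C_{n,\gamma}\,\beta_{p,X}^2\,A.
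\end{equation*}
In particular, $T_m$ is bounded if $\abs{\partial^\alpha m(\xi)}\lesssim\abs{\xi}^{-\abs{\alpha}}$ for $\alpha\in\{0,1\}^n$ with $\abs{\alpha}\leq\floor{n/2}+1$.
\end{theorem}

The main theorem of \cite{Hyt10} asserts the boundedness for $\gamma>1/\max(t,q')$, and for derivatives up to the order $\floor{n/\max(t,q')}+1$. Both are special cases, as $t\leq2\leq q$.

We will build $m$ from dilates of the symbols
\begin{equation*}
  b_{y,z}(\xi):=(1-e^{iy\cdot\xi})(1-e^{-iz\cdot\xi})e^{-2\abs{\xi}},\qquad y,z\in\R^n.
\end{equation*}
The following lemma is the only place where UMD is used.

\begin{lemma}\label{lem:walk}
Let $L,M$ be positive integers, and let $\abs{a_j}\leq1$ and $\abs{y_j},\abs{z}\leq2^L-1$. Then
\begin{equation*}
  \BNorm{\sum_{\abs{j}\leq M}a_jb_{y_j,z}(2^{-j}\,\cdot\,)}{\M}\leq2^{n+5}\beta^2L.
\end{equation*}
\end{lemma}

\begin{proof}
It suffices to get the bound $2^{n+5}\beta^2$ for the sum over the indices $j_1<\dots<j_N$ in one residue class modulo $L$. Put $s_k:=2^{-j_k}$, $u_k:=s_ky_{j_k}$ and $v_k:=s_kz$, and rename $a_{j_k}$ as $a_k$. The sum becomes
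\begin{equation*}
  \mu(\xi)=\sum_{k=1}^Na_k(1-e^{iu_k\cdot\xi})(1-e^{-iv_k\cdot\xi})e^{-2s_k\abs{\xi}}.
\end{equation*}
With $s_0:=2^Ls_1$, $s_{N+1}:=0$ and $u_{N+1}:=v_{N+1}:=0$, we have $\abs{u_k},\abs{v_k}\leq s_{k-1}-s_k$ for $1\leq k\leq N+1$.

\emph{The random walk.} The Poisson kernel $P_s(w)=C_ns(s^2+\abs{w}^2)^{-(n+1)/2}$ is a probability density with $\int P_s(w)e^{iw\cdot\xi}\ud w=e^{-s\abs{\xi}}$. If $\abs{u}\leq s$, then $\abs{(s,w)}\leq2\abs{(s,w-u)}$ in $\R^{n+1}$, and hence $P_s(w-u)\leq2^{n+1}P_s(w)$. Taking $s=s_{k-1}-s_k$ and $c:=2^{-n-3}$, we find that
\begin{equation*}
  \rho_k(w):=P_s(w)-cP_s(w)-cP_s(w-u_k)-cP_s(w-v_k)\geq0.
\end{equation*}
Let $\Omega_k:=\R^n\times\{0,1,2,3\}$. On its four sheets, define a measure and a function $Y_k:\Omega_k\to\R^n$ as follows:
\begin{equation*}
\begin{array}{l|cccc}
  \text{point} & (w,0) & (w,1) & (w,2) & (w,3)\\ \hline
  \text{density} & cP_s(w) & cP_s(w) & cP_s(w) & \rho_k(w)\\
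  Y_k & w & w+u_k & w+v_k & w
\end{array}
\end{equation*}
By the choice of $\rho_k$, this is a probability space, and $Y_k$ has the density $P_{s_{k-1}-s_k}$. Let $\sigma_k$ interchange $(w,0)$ with $(w,1)$, and let $\sigma_k'$ interchange $(w,0)$ with $(w,2)$, the other sheets staying fixed. Both maps preserve the measure. We work on the product $\Omega:=\Omega_1\times\dots\times\Omega_{N+1}$ and put $S:=Y_1+\dots+Y_{N+1}$.

\emph{Two martingale transforms.} Let $\mathscr{F}_k$ be the $\sigma$-algebra generated by the first $k$ coordinates, and $\E_k$ the corresponding conditional expectation. Define
\begin{equation*}
  D_kF:=\tfrac12\big(\E_kF-(\E_kF)\circ\sigma_k\big),\qquad
  D_k'F:=\tfrac12\big(\E_kF-(\E_kF)\circ\sigma_k'\big).
\end{equation*}
The $\sigma_k$-invariant sets in $\mathscr{F}_k$ form a $\sigma$-algebra $\mathscr{G}_k$ with $\mathscr{F}_{k-1}\subset\mathscr{G}_k\subset\mathscr{F}_k$, and $D_kF=\E_kF-\E(F|\mathscr{G}_k)$. So $U:=\sum_{k=1}^Na_kD_k$ is a martingale transform for the filtration $\mathscr{G}_1\subset\mathscr{F}_1\subset\mathscr{G}_2\subset\mathscr{F}_2\subset\cdots$, with coefficients $0,a_1,0,a_2,\dots$. By \eqref{eq:UMD}, it has norm at most $\beta$ on $L^p(\Omega;X)$, and likewise so has $U':=\sum_{k=1}^ND_k'$. Both $D_k$ and $D_k'$ are unchanged when composed on either side with $\E_k-\E_{k-1}$, so that $D_l'D_k=0$ for $l\neq k$. Therefore
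\begin{equation*}
  W:=U'U=\sum_{k=1}^Na_kD_k'D_k\quad\text{has norm at most $\beta^2$ on $L^p(\Omega;X)$.}
\end{equation*}

\emph{The symbol.} Let $\chi_\xi:=e^{iS\cdot\xi}$. By independence, $\E_k\chi_\xi=e^{i(Y_1+\dots+Y_k)\cdot\xi}e^{-s_k\abs{\xi}}$. If the $k$th coordinate lies in sheet $0$, which happens with probability $c$, then
\begin{equation*}
  D_k\chi_\xi=\tfrac12(1-e^{iu_k\cdot\xi})\E_k\chi_\xi,\qquad
  D_k'\chi_\xi=\tfrac12(1-e^{iv_k\cdot\xi})\E_k\chi_\xi.
\end{equation*}
Each of the other sheets is fixed by $\sigma_k$ or by $\sigma_k'$, so one of these two functions vanishes there. Since $D_k'$ is self-adjoint on $L^2(\Omega)$,
\begin{equation}\label{eq:symbol}
  \E\big(\overline{\chi_\xi}\,W\chi_\xi\big)
  =\sum_{k=1}^Na_k\E\big(D_k\chi_\xi\,\overline{D_k'\chi_\xi}\big)=\frac c4\mu(\xi).
\end{equation}

Now let $f\in\mathscr{S}(\R^n)\otimes X$. For each $x\in\R^n$, apply $W$ to the random variable $f(x+S)=\int\hat f(\xi)e^{ix\cdot\xi}\chi_\xi\ud\xi$. By Fubini's theorem, the result is
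\begin{equation*}
  G(x,\omega):=\int_{\R^n}\hat f(\xi)e^{ix\cdot\xi}(W\chi_\xi)(\omega)\ud\xi,
\end{equation*}
and \eqref{eq:symbol} shows that $\frac c4T_\mu f(x)$ is the expectation of $G(x-S(\omega),\omega)$. By Jensen's inequality and the translation invariance of Lebesgue measure,
\begin{equation*}
  \BNorm{\frac c4T_\mu f}{p}^p\leq\int_{\R^n}\E\Norm{G(x,\cdot)}{X}^p\ud x
  \leq\beta^{2p}\int_{\R^n}\E\Norm{f(x+S)}{X}^p\ud x=\beta^{2p}\Norm{f}{p}^p.
\end{equation*}
This is the required bound, as $4/c=2^{n+5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\delta\in(0,\gamma-\frac12)$ and a smooth even $\phi\geq0$, supported in $\{\frac12\leq\abs{\xi}\leq2\}$, with $\sum_{j\in\Z}\phi(2^{-j}\xi)=1$ for $\xi\neq0$. Let $\E_z$ denote the average over $z$ in the unit ball. The function
\begin{equation*}
  \theta(\xi):=e^{-2\abs{\xi}}\,\E_z(1-e^{-iz\cdot\xi})=e^{-2\abs{\xi}}\,\E_z\big(1-\cos(z\cdot\xi)\big)
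\end{equation*}
is smooth and positive for $\xi\neq0$. Lemma~\ref{lem:kernel}, applied to $m(2^j\,\cdot\,)$ and $\eta:=-\phi/\theta$, and Fourier inversion give functions $K_j$ with
\begin{equation}\label{eq:moment}
  \eta(\xi)m(2^j\xi)=\int_{\R^n}K_j(y)e^{iy\cdot\xi}\ud y,\qquad
  \sup_j\int_{\R^n}\abs{K_j(y)}(1+\abs{y})^\delta\ud y\lesssim A.
\end{equation}
As $\eta$ vanishes near the origin, $\int K_j=0$, and hence
\begin{equation}\label{eq:repr}
  \phi(\xi)m(2^j\xi)=\theta(\xi)\int_{\R^n}K_j(y)(1-e^{iy\cdot\xi})\ud y
  =\E_z\int_{\R^n}K_j(y)b_{y,z}(\xi)\ud y.
\end{equation}
Replace $\xi$ by $2^{-j}\xi$, sum over $\abs{j}\leq M$, and divide $\R^n$ into the shells $R_L:=\{y:2^{L-1}\leq1+\abs{y}<2^L\}$, $L\geq1$. This gives
\begin{equation}\label{eq:shells}
\begin{split}
  m(\xi)\sum_{\abs{j}\leq M}\phi(2^{-j}\xi)&=\sum_{L=1}^\infty m_L(\xi),\\
  m_L(\xi)&:=\E_z\sum_{\abs{j}\leq M}\int_{R_L}K_j(y)b_{y,z}(2^{-j}\xi)\ud y,
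\end{split}
\end{equation}
where the series converges uniformly because $\abs{b_{y,z}}\leq4$.

Fix $L$. By \eqref{eq:moment}, the numbers $\kappa_j:=\int_{R_L}\abs{K_j}$ satisfy $\kappa_j\lesssim2^{-\delta L}A$. Choose random points $y_j\in R_L$, independent of each other and of $z$, with the densities $1_{R_L}\abs{K_j}/\kappa_j$, and let $a_j:=\kappa_jK_j(y_j)/\abs{K_j(y_j)}$. (If $\kappa_j=0$, take $a_j=0$ and any $y_j\in R_L$.) Then
\begin{equation*}
  m_L(\xi)=\E_z\,\E_{(y_j)}\sum_{\abs{j}\leq M}a_jb_{y_j,z}(2^{-j}\xi),\qquad\abs{a_j}\lesssim2^{-\delta L}A.
\end{equation*}
Lemma~\ref{lem:walk} applies to every outcome of this sum, so $\Norm{m_L}{\M}\lesssim L2^{-\delta L}\beta^2A$, uniformly in $M$. These bounds are summable in $L$. Letting $M\to\infty$ in \eqref{eq:shells}, we obtain $\Norm{m}{\M}\lesssim\beta^2A$. The last assertion of the theorem now follows from Lemma~\ref{lem:deriv}.
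\end{proof}

\section{Variants and remarks}

The same proof covers the Sobolev form of H\"ormander's condition. Moreover, one of the two martingale transforms can be spared when the symbol is even; a linear bound of this kind was proved for Calder\'on--Zygmund operators with even kernels on the line by Pott and Stoica \cite{PS}. For general symbols the power $\beta^2$ cannot be lowered, as Lorist and van Neerven \cite{LvN} have shown for the Hilbert transform.

\begin{corollary}
Let $\phi$ be as above. In Theorem~\ref{thm:main}, the condition \eqref{eq:MH} may be replaced by $\sup_j\Norm{\phi\,m(2^j\,\cdot\,)}{H^s(\R^n)}\leq A$ for some $s>n/2$, with a constant depending on $n$, $s$ and $\phi$. Under either condition, an even symbol satisfies $\Norm{m}{\M}\lesssim\beta_{p,X}A$.
\end{corollary}

\begin{proof}
The hypothesis on $m$ was used only through its boundedness and \eqref{eq:moment}. Under the Sobolev condition, $m$ is bounded by the Sobolev embedding. Since $1/\theta$ agrees with a test function near the support of $\phi$, we have $\Norm{\eta\,m(2^j\,\cdot\,)}{H^s}\lesssim A$, and the Cauchy--Schwarz inequality gives \eqref{eq:moment} for $0<\delta<s-n/2$.

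If $m$ is even, take $\theta(\xi):=e^{-2\abs{\xi}}$. The kernels $K_j$ are then even, so \eqref{eq:repr} holds with $(1-\cos(y\cdot\xi))e^{-2\abs{\xi}}$ in place of $b_{y,z}(\xi)$. For these symbols, Lemma~\ref{lem:walk} holds with $\beta$ in place of $\beta^2$. Indeed, use $U$ instead of $W$ in its proof; then the sheets $0$ and $1$ both contribute, and \eqref{eq:symbol} becomes
\begin{equation*}
  \E\big(\overline{\chi_\xi}\,U\chi_\xi\big)=\sum_{k=1}^Na_k\E\abs{D_k\chi_\xi}^2
  =c\sum_{k=1}^Na_k\big(1-\cos(u_k\cdot\xi)\big)e^{-2s_k\abs{\xi}}.\qedhere
\end{equation*}
\end{proof}

\begin{remark}
One can locate the step at which cotype became unnecessary. In \cite{Hyt10}, the triangle inequality is applied to an integral over a single point $y$, shared by all scales. The coefficients $K_j(y)$ then remain inside a randomized sum, and removing them by the ordinary contraction principle would cost a quantity of the form $\int\sup_j\abs{K_j}$. Cotype serves to move the supremum outside the integral, at the price of an $L^{\tilde q}$ norm with $\tilde q>q$. With a separate point $y_j$ for each scale, the cost on a shell is $\sup_j\int_{R_L}\abs{K_j}$ from the start, and Plancherel's theorem controls this. The argument does use that the phases $K_j(y)/\abs{K_j(y)}$ are scalars, so it makes no claim about the operator-valued multipliers of \cite{GW}.
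\end{remark}

\end{document}
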